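\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Phat}{\widehat{\mathbb{P}}}
\newcommand{\Ehat}{\widehat{\mathbb{E}}}
\newcommand{\Pbar}{\overline{\mathbb{P}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ex}{\mathfrak{e}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}

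\begin{document}

\vglue30pt

\begin{center}
\Large\bf Stable spheres: the metric spaces behind\\ the dilute growth-fragmentation processes
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\leftskip=2truecm \rightskip=2truecm \baselineskip=15pt \small

\noindent{\slshape\bfseries Summary.} The stable growth-fragmentation processes with parameter $\theta\in(1,\frac32)$ arise by slicing random planar maps with high vertex degrees at heights. These maps are conjectured to have a metric scaling limit, the \emph{stable sphere}. We prove that they are tight for the Gromov--Hausdorff--Prokhorov topology, and that every subsequential limit is almost surely homeomorphic to the two-dimensional sphere and has Hausdorff dimension $\frac{2\theta+1}{2\theta-2}$. This holds for maps with a given number of edges and for maps with a given large root degree. Uniqueness of the limit is not proved. Our arguments use no bijective encoding of distances. They rest on a many-to-one formula, which compares the neighbourhoods of all the edges of the map with the spine of a discrete growth-fragmentation.

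}

\bigskip
\bigskip

\section{Introduction}

A growth-fragmentation process records the sizes of cells which grow, shrink and divide. Bertoin \cite{Ber17} built the self-similar ones from a positive self-similar Markov process, each negative jump of which starts a new cell. Da Silva and Pardo \cite{DSP} allowed the cells to carry finitely many types, and showed that the main tools survive. Under a Cram\'er condition there are two intrinsic martingales, with exponents $\omega_-<\omega_+$. Each of them defines a change of measure with a spine, and the limit of the first has a tail of exponent $\omega_+/\omega_-$.

The motivation for this theory, in \cite{DSP} as in most of the literature, is geometric. Cut a large random planar map at a given distance from its root, and record the lengths of the resulting cycles. Bertoin, Budd, Curien and Kortchemski \cite{BCK,BBCK} proved that these lengths converge, as the distance varies, to growth-fragmentations indexed by $\theta\in(1,\frac32]$. For $\theta=\frac32$ the continuum space which is being cut is known: it is the Brownian disc \cite{LGR}. For $\theta<\frac32$ this space has been missing. The discrete objects are the duals of Boltzmann maps with large faces in the dilute phase. Budd and Curien \cite{BC} computed their volume growth and conjectured that they have scaling limits, which they called stable spheres. Curien, Miermont and Riera \cite{CMR}, who obtained the scaling limit of the primal maps, record the expectation that the dual limits are topological spheres of dimension $\frac{2\theta+1}{2\theta-2}$.

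The difficulty is that no bijection is known to encode dual distances. Such bijections underlie the tightness of the primal maps \cite{LGM} and the determination of the dimension and topology of the Brownian sphere \cite{LG07,LGP,Mie08}. For the dual maps, the available limit theorems concern distances to a single point: the growth of balls \cite{BC}, their boundary lengths and genealogy \cite{BBCK,BCR}, and the tree of first passage percolation geodesics to the root, from which Kammerer \cite{Kam} constructed candidates for the limit. Such results control the diameter, but not the number of small balls needed to cover the map. To our knowledge, even the existence of subsequential limits was open.

Our main result (Theorem \ref{thm:main}) establishes tightness, the topology and the dimension for every $\theta\in(1,\frac32)$. It also gives the volume of small balls in the limit up to logarithmic factors. We do not prove that the limit is independent of the subsequence. The conjecture is therefore brought to the stage that the Brownian sphere had reached after \cite{LG07,LGP}.

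From \cite{BBCK,DSP} we take the scheme of the proof, although no continuum result of these papers is needed. We explore the map by layers from an arbitrary edge, towards a large face. Summing over the edge gives a many-to-one formula, in which the law associated with $\omega_+$ appears (Section \ref{sec:spine}). The large face also absorbs the conditioning on the number of edges. Along the spine, a ball is very unlikely to have a small volume. A bootstrap across scales turns this into a bound for all balls at once, and tightness follows (Section \ref{sec:geometry}). For the topology, we show that no small ball separates two large pieces of the map. The delicate case is that of a ball containing a vertex of high degree, which is much more likely to separate than a typical ball. Such a ball also has an unusually large volume, and we compare these two effects by a compensation argument (Proposition \ref{prop:large}).

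Several ingredients come from elsewhere. The exploration by layers is that of \cite{Bud16,BC}. The role of lower mass bounds in tightness is explained in \cite{ALW}, and a bootstrap across scales was used to obtain such bounds for uniform spanning trees in \cite{ANS}. The use of regular convergence to identify a sphere follows Miermont \cite{Mie08}.

\tableofcontents

\section{Random planar maps with high degrees}\label{sec:maps}

We first present the model and the main theorem. We then reduce the two versions of the theorem to estimates on a single family of laws. We refer to \cite{Cur} for background.

\bigskip
\noindent\textbf{Boltzmann maps.}
All maps are finite, planar, bipartite and rooted, and $|\m|$ is the number of edges of $\m$. Let $\Mcal^{(m)}$ be the set of maps whose root face has degree $2m$; the set $\Mcal^{(0)}$ contains only the vertex map. Given nonnegative weights $\mathbf q=(q_k)_{k\ge1}$, let $w(\m)$ be the product of $q_{\deg(f)/2}$ over the faces $f$ other than the root face. Set $W^{(m)}=w(\Mcal^{(m)})$, and let $\Pb^{(m)}$ be the probability measure $w/W^{(m)}$ on $\Mcal^{(m)}$.

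We work under the assumption of \cite{BC,BBCK} that $\mathbf q$ is critical, non-generic and dilute. This means that $g(z)=1+\sum_k\binom{2k-1}{k}q_kz^k$ satisfies $g(Z)=Z$ and $g'(Z)=1$ for some $Z>0$, and that, with $\gamma=4Z$, the sequence $q_k\gamma^kk^{a}$ has a positive finite limit for some $a\in(2,\frac52)$. We put
\[
\theta=a-1,\qquad \omega=a-\tfrac12,\qquad \beta=a-2,\qquad D=\frac{\omega}{\beta}=\frac{2\theta+1}{2\theta-2}.
\]
Thus $\theta=1+\beta=\omega-\frac12$. The growth-fragmentation of \cite{BBCK} has exponents $\omega_-=\omega$ and $\omega_+=\omega+1$. Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $\mathbf q$, and on the parameters shown as subscripts.

We use the following facts from \cite{Bud16,BC} and \cite[Chapter 5]{Cur}. One has $W^{(m)}\asymp\gamma^mm^{-a}$ for $m\ge1$. The formulas
\[
\nu(k)=q_{k+1}\gamma^k,\qquad \nu(-k-1)=2W^{(k)}\gamma^{-k-1},\qquad k\ge0,
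\]
define a centred probability measure on $\mathbb Z$, with $\nu(j)\asymp|j|^{-a}$ for $j\le-1$ and for large $j$. Finally, let $h(p)=2p\binom{2p}{p}4^{-p}$ for $p\ge1$ and $h(p)=0$ for $p\le 0$. Then
\begin{equation}\label{eq:harmonic}
\sum_{j\in\mathbb Z}\nu(j)h(p+j)=h(p),\qquad p\ge1.
\end{equation}
Note that $h(1)=1$ and $h(p+1)/h(p)=1+\frac1{2p}$. In particular $h$ is increasing and $h(p)\asymp\sqrt p$.

\bigskip
\noindent\textbf{Dual distances and the main result.}
We view the dual $\m^\dagger$ of a map $\m$ as a metric graph with edges of length one, and write $d$ for its distance. A face of $\m$ is identified with its dual vertex, and an edge of $\m$ with the midpoint of its dual edge. Let $B(e,r)$ be the set of edges within distance $r$ of the edge $e$, and let $|B(e,r)|$ be its cardinality. We define the metric measure space
\[
\Scal(\m)=\big(\m^\dagger,\ |\m|^{-1/D}d,\ \text{uniform probability on the edges}\big).
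\]
Let $M^{(\ell)}$ have law $\Pb^{(\ell)}$. For large $n$, let $M_n$ be a map with $n$ edges, chosen with probability proportional to the product of $q_{\deg(f)/2}$ over all its faces.

\begin{Thm}\label{thm:main}
The sequences $(\Scal(M_n))_n$ and $(\Scal(M^{(\ell)}))_\ell$ are tight for the Gromov--Hausdorff--Prokhorov topology. If $(S,d,\mu)$ is the limit in law of a subsequence of either of them, then almost surely:
\begin{itemize}
\item[(i)] $S$ is homeomorphic to the two-dimensional sphere;
\item[(ii)] $S$ has Minkowski dimension $D$, and every non-empty open subset of $S$ has Hausdorff dimension $D$;
\item[(iii)] for all small enough $\eps$, every ball of radius $\eps$ has mass at least $\eps^D|\log\eps|^{-4D}$; and for $\mu$-almost every $x$, the ball of radius $\eps$ around $x$ has mass at most $\eps^D|\log \eps|^{17}$ for all small enough $\eps$.
\end{itemize}
\end{Thm}

\begin{Rk}
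The dimension $D$ ranges over $(4,\infty)$. The limits for different values of $a$ are therefore mutually singular, and singular with respect to the Brownian sphere. We shall see that $|M^{(\ell)}|/\ell^{\omega}$ is tight in $(0,\infty)$, so that distances in $M^{(\ell)}$ are of order $\ell^\beta$. On this scale, the boundary lengths of the balls around the root face converge to the growth-fragmentation with parameter $\theta$ \cite[Section 6]{BBCK}. Along a subsequence, this process is thus obtained jointly with a random metric sphere.
\end{Rk}

The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:proof}.

\bigskip
\noindent\textbf{Counting estimates.}
Let $W^{(p,m)}$ be the total weight of the maps in $\Mcal^{(p)}$ having a second distinguished face, of degree $2m$, which is rooted and carries no weight. For $K\ge1$, we call a pair $(\ell,N)$ \emph{$K$-balanced} if $K^{-1}\le N\ell^{-\omega}\le K$. The next result is proved in the appendix.

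\begin{Prop}\label{prop:count}
Let $p,m,N,k\ge1$.
\begin{itemize}
\item[(i)] $W^{(p,m)}=\frac{pm}{p+m}\binom{2p}{p}\binom{2m}{m}Z^{p+m}$. The maps with $N$ edges carry at most a fraction $Cm^{-\omega}$ of this weight.
\item[(ii)] $\Pb^{(m)}(|\m|=N)\le C\min\big(m^{-\omega},\,m^{\omega+1}N^{-2-1/\omega}\big)$.
\item[(iii)] For large $N$, we have $\Pb^{(1)}(|\m|=N)\ge cN^{-2-1/\omega}$, and $\Pb^{(m)}(|\m|=N)\ge c_Km^{-\omega}$ whenever $(m,N)$ is $K$-balanced.
\item[(iv)] Under $\Pb^{(1)}$, the origin of the root edge has degree at least $k$ with probability at most $Ce^{-ck}$.
\end{itemize}
\end{Prop}

By (ii), $|M^{(\ell)}|/\ell^\omega$ is tight in $(0,\infty)$, and
\begin{equation}\label{eq:tail}
\Eb^{(m)}[|\m|]\le Cm^\omega,\qquad \Pb^{(m)}(|\m|\ge L^\omega)\le C(m/L)^{\omega+1}\qquad (L\ge1).
\end{equation}
The second bound is the discrete counterpart of the tail of exponent $\omega_+/\omega_-$ in \cite{BBCK,DSP}.

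\bigskip
\noindent\textbf{Reduction to balanced maps.}
We shall repeatedly \emph{open} an oriented edge into a face of degree $2$, which becomes the root face. This identifies rooted maps with $n$ edges, all faces being weighted, with maps of $\Mcal^{(1)}$ having $n+1$ edges.

Write $\Pb_{\ell,N}=\Pb^{(\ell)}(\,\cdot\mid|\m|=N)$. For a set $A$ of maps, put
\[
\Pbar_K(A)=\limsup_{N\to\infty}\ \max\big\{\Pb_{\ell,N}(A):\ (\ell,N)\text{ is $K$-balanced}\big\}.
\]

\begin{Lem}\label{lem:transfer}
Let $(A_J)$ be sets of maps which are invariant under re-rooting, and suppose that $\Pbar_K(A_J)\to0$ as $J\to\infty$ for every $K$. Then $\limsup_n\Pb(M_n\in A_J)$ and $\limsup_\ell\Pb(M^{(\ell)}\in A_J)$ tend to $0$ as $J\to\infty$.
\end{Lem}

\begin{proof}
For $M^{(\ell)}$ it suffices to condition on the number of edges. For $M_n$, the largest face degree divided by $n^{1/\omega}$ is tight in $(0,\infty)$, by the convergence of the coding walk to a stable excursion \cite{LGM,Mar}. Up to an event whose probability is small for large $K$, the map therefore has a face of degree $2\ell$ with $(\ell,n)$ $K$-balanced. Moving the root to this face gives
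\[
\Eb\big[\#\{\text{faces of degree }2\ell\}\,\one_{\{M_n\in A_J\}}\big]
=\frac n\ell\cdot\frac{q_\ell W^{(\ell)}\,\Pb^{(\ell)}(|\m|=n)}{W^{(1)}\,\Pb^{(1)}(|\m|=n+1)}\,\Pb_{\ell,n}(A_J)
\le\frac{C_K}{\ell}\,\Pb_{\ell,n}(A_J),
\]
by Proposition \ref{prop:count}. The sum of $1/\ell$ over the balanced values of $\ell$ is bounded.
\end{proof}

Let $\Delta$ denote the largest vertex degree of $\m$, that is, the largest face degree of $\m^\dagger$.

\begin{Lem}\label{lem:degree}
$\Pbar_K(\Delta>\log^2|\m|)=0$.
\end{Lem}

\begin{proof}
By re-rooting and Proposition \ref{prop:count}(iv), the rooted maps with $N$ edges and $\Delta>\log^2N$ have total weight at most $CNe^{-c\log^2N}$, all faces being weighted. It remains to divide by $q_\ell W^{(\ell)}\Pb^{(\ell)}(|\m|=N)$, which is at least $c_KN^{-C}$.
\end{proof}

\section{The cell system and its spine}\label{sec:spine}

\subsection{Exploration by layers}

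We recall the peeling process of \cite{Bud16,BC}. At time $k$ we have an explored map $\ex_k$ with a hole of perimeter $2P_k$. The whole map is recovered by gluing an element of $\Mcal^{(P_k)}$, the \emph{content} of the hole, into it. Initially only the root face is explored. At each step we select an edge on the boundary of the hole, and one of two things happens.
\begin{itemize}
\item A new face, of degree $2j$, is revealed behind this edge. Then $P_{k+1}=P_k+j-1$.
\item The edge is glued to another boundary edge. The hole splits into two holes, whose half-perimeters add up to $P_k-1$. We \emph{fill} one of them by revealing its content, and \emph{keep} the other.
\end{itemize}
The holes are the cells of a discrete growth-fragmentation. Under $\Pb^{(\ell)}$, and given the past, their contents are independent, with law $\Pb^{(m)}$ for a hole of half-perimeter $m$. An edge of $\ex_k$ is \emph{inner} if it is not on the boundary of the hole. Each step creates one inner edge, in addition to the edges of the filled content. We write $\xi_k=P_{k+1}-P_k$, and $(\Fcal_k)$ for the filtration of the exploration.

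The \emph{height} of a face is its dual distance to the root face. The height of a boundary edge is that of the explored face next to it. The exploration \emph{by layers} \cite{BC} is a deterministic rule for selecting the edges, with the following properties. At time $k$ all boundary edges have height $H_k$ or $H_k+1$. The selected edge has height $H_k$, and a face revealed behind it has height $H_k+1$. At time $\tau_r=\min\{k:H_k=r\}$ all boundary edges have height $r$. We call $[\tau_r,\tau_{r+1})$ the $r$-th \emph{layer}.

A step creates no boundary edge of height $H_k$. It removes at least one of them and at most $1+2\xi_k^-$, where $\xi_k^-=\max(-\xi_k,0)$. Once $P_k\le x$, the current layer thus ends within $2x$ steps. This gives the deterministic bound
\begin{equation}\label{eq:steps}
\#\{k<\tau_r:\ P_k\le x\}\le 2xr .
\end{equation}

\subsection{A change of measure and the many-to-one formula}

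Let $\Phat$ be the law of the following exploration by layers, started from a root face of degree $2$. When $P_k=p$:
\begin{itemize}
\item a face of degree $2j$ is revealed with probability $\nu(j-1)h(p+j-1)/h(p)$;
\item on each of the two sides of the selected edge, a hole of half-perimeter $m$ is filled with probability $\frac12\nu(-m-1)h(p-m-1)/h(p)$, and its content has law $\Pb^{(m)}$.
\end{itemize}
These probabilities add up to one by \eqref{eq:harmonic}. This is the exploration of the infinite Boltzmann map \cite{Bud16}. Since $h(p)\gamma^p/W^{(p)}\asymp p^{\omega+1}$, it is also the discrete version of the spine associated with $\omega_+$. The transition probabilities telescope: if $\ex$ is a possible value of $\ex_{\tau_r}$, with a hole of half-perimeter $p$, then
\begin{equation}\label{eq:telescope}
\Phat(\ex_{\tau_r}=\ex)=w(\ex)\gamma^{p-1}h(p),
\end{equation}
where the hole carries no weight. Note that $\ex_{\tau_r}$ determines the history of the exploration.

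Now let $\m\in\Mcal^{(\ell)}$, with root face $f_*$, and let $e$ be an edge of $\m$, oriented arbitrarily. Open $e$ and explore by layers from the resulting face, always keeping the hole which contains $f_*$. The height of a face $f$ is then $d(e,f)+\frac12$. The distance from $e$ to another edge is the smaller height of the two faces next to it. If $d(e,f_*)\ge r$, the exploration reaches time $\tau_r$ without revealing $f_*$. We denote the explored map at that time by $\mathfrak h_r(e)$.

\begin{Prop}\label{prop:many}
For every integer $r\ge1$ and every nonnegative function $\Phi$,
\begin{equation}\label{eq:many1}
\Eb^{(\ell)}\Big[\sum_{e:\,d(e,f_*)\ge r}\Phi(\mathfrak h_r(e))\Big]\le C\ell^\omega\,\Ehat\Big[\Phi(\ex_{\tau_r})\frac{\ell}{\ell+P_{\tau_r}}\Big].
\end{equation}
If $(\ell,N)$ is $K$-balanced and $N$ is large, then
\begin{equation}\label{eq:many2}
\Eb_{\ell,N}\Big[\sum_{e:\,d(e,f_*)\ge r}\Phi(\mathfrak h_r(e))\Big]\le C_KN\,\Ehat\big[\Phi(\ex_{\tau_r})\big].
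\end{equation}
\end{Prop}

\begin{proof}
We bound the sums by the sums over both orientations of $e$. A map with an oriented edge $e$ such that $\mathfrak h_r(e)=\ex$ is obtained by gluing, into the hole of $\ex$, a map with a second rooted face of degree $2\ell$. Let $p$ be the half-perimeter of this hole. By Proposition \ref{prop:count}(i) and \eqref{eq:telescope}, the expected number of such edges under $\Pb^{(\ell)}$ is at most
\[
\frac{w(\ex)W^{(p,\ell)}}{W^{(\ell)}}=\frac{2\binom{2\ell}{\ell}Z^{\ell+1}}{W^{(\ell)}}\cdot\frac{\ell}{\ell+p}\cdot\Phat(\ex_{\tau_r}=\ex).
\]
The first factor is of order $\ell^\omega$, which gives \eqref{eq:many1}. The condition $|\m|=N$ prescribes the number of edges of the glued map. This multiplies the bound by at most $C\ell^{-\omega}$, whatever the size of $\ex$. Dividing by $\Pb^{(\ell)}(|\m|=N)\ge c_K\ell^{-\omega}$ gives \eqref{eq:many2}.
\end{proof}

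\subsection{The perimeter along the spine}

\begin{Lem}\label{lem:layers}
The following bounds hold for real $y\ge1$ and integer $t\ge1$, uniformly over the state from which the chain $\Phat$ is started.
\begin{itemize}
\item[(i)] $\Ehat[\#\{k:P_k\le y\}]\le Cy^\theta$.
\item[(ii)] $\Ehat[\#\{r>H_0:P_{\tau_r}\le y\}]\le Cy^\beta$.
\item[(iii)] $\Ehat[H_t-H_0]\le Ct^{\beta/\theta}$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) The process $1/h(P_k)$ is a supermartingale. Hence, for a large constant $A$, the chain started above $Ay$ never visits $[1,y]$ with probability at least $\frac12$. Since $h$ is increasing, each step from $[1,y]$ ends above $Ay$ with probability at least $\nu([Ay,\infty))\ge cy^{-\theta}$. The number of visits to $[1,y]$ is therefore dominated by a geometric variable with mean at most $Cy^\theta$.

(ii) Let $z$ be a power of $2$, and suppose that a layer starts with $P_{\tau_r}\in[z,2z)$. As long as $P_k\in[z/2,3z]$,
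\[
\Ehat\big[\,|\xi_k|\wedge z\mid\Fcal_k\big]\le C\sum_j\nu(j)(|j|\wedge z)(1+|j|/z)^{1/2}\le C,
\]
because $a>2$. Take $t=\lfloor cz\rfloor$ with $c\le\frac12$ small. By Markov's inequality, with probability at least $\frac12$ the sum of $|\xi_k|$ over the next $t$ steps is less than $z/2$. These steps then remove fewer than $2z$ edges. So the times $\tau_r,\dots,\tau_r+t$ all belong to the layer, and $P_k\le3z$ at each of them.

Every such layer thus contains, in conditional mean, at least $cz/2$ times with $P_k\le3z$. By (i), the expected number of such layers is at most $Cz^{\theta-1}=Cz^\beta$. Now sum over $z\le y$.

(iii) Consider the layers which start and end during the first $t$ steps. One which starts with half-perimeter larger than $y$ requires the removal of more than $2y$ edges. As $h$ is increasing, $\Ehat[1+2\xi_k^-\mid\Fcal_k]\le C$. Together with (ii), this gives $\Ehat[H_t-H_0]\le1+Cy^\beta+Ct/y$. Choose $y=t^{1/\theta}$.
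\end{proof}

From now on the chain starts from $P_0=1$ and $H_0=0$. Put $P^*_r=\max_{k\le\tau_r}P_k$.

\begin{Lem}\label{lem:max}
For $s\in(0,\omega-1)$, $r\ge1$ and $x>0$, we have $\Phat(P_r^*\ge x)\le C_s\,(r^{1/\beta}/x)^s$.
\end{Lem}

\begin{proof}
Let $p=r^{1/\beta}$, $F(y)=(y+p)^s$ and $\varphi(y)=y^{-1/2}(y+p)^{1-\omega}$. We claim that for integers $y\ge1$,
\begin{equation}\label{eq:drift}
\sum_j\nu(j)\frac{h(y+j)}{h(y)}\big(F(y+j)-F(y)\big)\le C_s\,\varphi(y)F(y).
\end{equation}
The terms with $j<-y/2$ are nonpositive. For $|j|\le y/2$, we use the concavity of $F$, the estimate $h(y+j)/h(y)=1+O(|j|/y)$, and the fact that $\nu$ is centred. These terms contribute at most
\[
F'(y)\Big(\Big|\sum_{|j|\le y/2}j\nu(j)\Big|+\frac Cy\sum_{|j|\le y/2}j^2\nu(j)\Big)\le CF(y)\frac{y^{2-a}}{y+p}\le C\varphi(y)F(y),
\]
where the last step uses $a<\frac52$. The terms with $j>y/2$ contribute at most
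\[
CF(y)\,y^{-1/2}\sum_{j\ge1}j^{1/2-a}\min\Big(\frac{j}{y+p},\Big(\frac{j}{y+p}\Big)^s\Big)\le C_s\,\varphi(y)F(y),
\]
because $a<\frac52$ and $s<a-\frac32$. This proves \eqref{eq:drift}.

It follows that $F(P_k)\exp(-C_s\sum_{i<k}\varphi(P_i))$ is a supermartingale. Summing \eqref{eq:steps} over the powers $z$ of $2$,
\[
\sum_{k<\tau_r}\varphi(P_k)\le\sum_z4zr\,\varphi(z)\le Crp^{3/2-\omega}=C.
\]
Since $F(P_0)\le(2p)^s$, the maximal inequality concludes the proof.
\end{proof}

\subsection{The volume along the spine}

Most of the volume of a ball comes from the filled holes, so we first study their contents. Given a constant $A$ and an integer $p$, we call a map of $\Mcal^{(m)}$ \emph{$p$-good} if $p\le m\le 2p$ and at least $p^\omega/2$ of its edges lie within distance $Ap^\beta$ of its root face.

\begin{Lem}\label{lem:good}
There are $A$ and $p_0$ such that, for $p\ge p_0$,
\[
\Phat\big(\text{a hole with $p$-good content is filled at time }k+1\mid\Fcal_k\big)\ge cp^{-\theta}\qquad\text{on }\{P_k\ge4p\}.
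\]
\end{Lem}

\begin{proof}
Let $p\le m\le2p$. By Proposition \ref{prop:count}(iii), $\Pb^{(m)}(|\m|\ge m^\omega)\ge c_1$ for large $p$. Let $X$ be the number of edges at distance at least $R=\lfloor Ap^\beta\rfloor$ from the root face. Apply \eqref{eq:many1} with $\Phi=1$, average over $r\in\{1,\dots,R\}$, and use Lemma \ref{lem:layers}(ii). For any $y\ge1$ this gives
\[
\Eb^{(m)}[X]\le Cm^\omega\Big(\frac my+\frac{y^\beta}{R}\Big).
\]
With $y=A^{1/2}m$, the right-hand side is at most $CA^{-1/2}m^\omega$. For large $A$, the map is therefore $p$-good with probability at least $c_1/2$. Finally, when $P_k\ge4p$, a hole of half-perimeter $m\in[p,2p]$ is filled with probability at least $cm^{-a}$. Sum over $m$.
\end{proof}

We fix $A$ and $p_0\ge4$ as in the lemma, and speak of $p$-good holes. Let $V(r)$ be the number of edges within distance $r$ of the opened edge. It is a function of $\ex_{\tau_{\lfloor r\rfloor+1}}$. Distinct filled holes contain distinct edges, apart from the two copies of the opened edge. Hence, if $G$ holes filled up to time $\tau_r$ are $p$-good, then
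\begin{equation}\label{eq:goodvol}
V(r+1+Ap^\beta)\ge Gp^\omega/4 .
\end{equation}

\begin{Prop}\label{prop:vol}
For all $r\ge1$ and $\lambda\ge1$,
\[
\Phat\big(V(r)<r^D/\lambda\big)\le C\exp(-c\lambda^{1/D})\qquad\text{and}\qquad\Phat\big(V(r)>\lambda r^D\big)\le C\lambda^{-1/4}.
\]
\end{Prop}

\begin{proof}
Let $p\ge p_0$, start the chain from any state, and run it for $t=\lceil A_1p^\theta\rceil$ steps, with $A_1$ a large constant. By Lemma \ref{lem:layers}(i), with probability at least $\frac78$ half of these steps start from a half-perimeter of at least $4p$. By Lemma \ref{lem:good}, a $p$-good hole is therefore filled with probability at least $\frac34$. By Lemma \ref{lem:layers}(iii), we have $H_t-H_0<b:=\lceil A_2p^\beta\rceil$ with probability at least $\frac34$, for a large constant $A_2$.

So, from any state, with probability at least $\frac12$ a $p$-good hole is filled before the height has increased by $b$. By the Markov property at the times $\tau_b,\tau_{2b},\dots$, the probability that no $p$-good hole is filled up to time $\tau_{ib}$ is at most $2^{-i}$.

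For the first bound we may assume that $r^D/\lambda>1$, since $V(r)\ge1$. Let $p\ge p_0$ be the least integer with $p^\omega/4\ge r^D/\lambda$, so that $p^\beta\le Cr\lambda^{-1/D}$. There is an integer $i\ge c\lambda^{1/D}-C$ such that $ib+1+Ap^\beta\le r$. The bound now follows from \eqref{eq:goodvol}.

For the second bound, let $\rho=\lfloor r\rfloor+1$ and $x=\lambda^{1/2}r^{1/\beta}$. Then $V(r)$ is at most the number of inner edges of $\ex_{\tau_\rho}$. By \eqref{eq:tail}, a step from a half-perimeter of at most $x$ creates on average at most $1+C\sum_{1\le m<x}m^{\omega-a}\le Cx^{1/2}$ inner edges. By \eqref{eq:steps}, there are at most $2x\rho$ such steps. Markov's inequality and Lemma \ref{lem:max} with $s=\frac12$ give
\[
\Phat(V(r)>\lambda r^D)\le\Phat(P_\rho^*>x)+\frac{Cx^{3/2}r}{\lambda r^D}\le C\lambda^{-1/4},
\]
since $\frac{3}{2\beta}+1=D$.
\end{proof}

\subsection{Large holes close to the root}

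The next estimate is the key to the topology. We fix $s\in(\frac12,\omega-1)$, which is possible precisely because $a>2$.

The probability that a large hole is filled early is not small enough for a union bound over all the balls of the map. It is dominated by explorations whose perimeter becomes large. These explorations fill many good holes, and we shall be able to divide by their number.

\begin{Prop}\label{prop:large}
Let $L\ge p\ge p_0$, $\Gamma\ge2$, and let $r$ be an integer with $1\le r\le4Ap^\beta$. Let $G$ be the number of $p$-good holes filled up to time $\tau_r$. Let $E$ be the event that a hole containing at least $L^\omega$ edges is filled up to time $\tau_r$. Then
\[
\Ehat\Big[\frac{\one_E\,\one_{\{G\le\Gamma\}}}{1+G}\Big]\le C\,(p/L)^{\theta+s}\log\Gamma .
\]
\end{Prop}

\begin{proof}
By \eqref{eq:tail}, a step from the half-perimeter $x$ fills a hole with at least $L^\omega$ edges with probability at most
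\[
C\sum_{1\le m<x}m^{-a}\min\big(1,(m/L)^{\omega+1}\big)\le C\psi(x),\qquad\psi(x):=(x\wedge L)^{3/2}L^{-\omega-1}.
\]
Let $G_k$ be the number of $p$-good holes filled up to time $k$. Since $G_k\le G$ for $k\le\tau_r$, the expectation in the statement is at most
\[
C\,\Ehat\Big[\sum_{k<\tau_r}\psi(P_k)\frac{\one_{\{G_k\le\Gamma\}}}{1+G_k}\Big].
\]
By \eqref{eq:steps}, at most $8pr\le Cp^\theta$ terms have $P_k<4p$. For the other terms, Lemma \ref{lem:good} gives $1\le Cp^\theta\,\Ehat[G_{k+1}-G_k\mid\Fcal_k]$. We insert this inequality, remove the conditioning, and only then bound $\psi(P_k)$ by $\psi(P^*_r)$. Since
\[
\sum_k\frac{(G_{k+1}-G_k)\one_{\{G_k\le\Gamma\}}}{1+G_k}\le1+\log(1+\Gamma),
\]
we obtain the bound $Cp^\theta\log\Gamma\cdot\Ehat[\psi(P_r^*)]$. Lemma \ref{lem:max} gives $\Ehat[(P^*_r\wedge L)^{3/2}]\le Cp^sL^{3/2-s}$. The result follows because $\omega-\frac12=\theta$.
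\end{proof}

\section{The geometry of the rescaled maps}\label{sec:geometry}

Throughout this section $K$ is fixed, $(\ell,N)$ is $K$-balanced, and $N$ is large. For a map with $N$ edges we put
\[
r_j=2^{-j}N^{1/D},\qquad\text{so that}\qquad r_j^D=2^{-jD}N .
\]

\subsection{The neighbourhood of the root face}

Proposition \ref{prop:many} says nothing about edges close to $f_*$. To treat them, we explore by layers from $f_*$ itself, always keeping the hole with the larger perimeter. Ties are broken by a fixed rule.

\begin{Lem}\label{lem:root}
Let $\rho\ge1$ be an integer and $\eps=\rho N^{-1/D}$. With $\Pb_{\ell,N}$-probability at least $1-C_K\eps^{1/2}$, this exploration reaches time $\tau_\rho$, and $\ex_{\tau_\rho}$ has at most $\eps^{1/2}N$ inner edges.
\end{Lem}

\begin{proof}
We first work under $\Pb^{(\ell)}$. Let $\sigma$ be the minimum of $\tau_\rho$ and of the exit time of $(P_k)$ from $[\ell/2,2\ell]$. Then $\sigma\le t:=4\ell\rho$ by \eqref{eq:steps}. Also $P_\sigma\ge\ell/5$, because the larger hole is kept.

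Put $\widetilde W(p)=W^{(p)}\gamma^{-p}\asymp p^{-a}$. A step from $p$ to $p+j$ has probability at most $\nu(j)\widetilde W(p+j)/\widetilde W(p)$. These factors telescope, and $\widetilde W(P_\sigma)\le C\widetilde W(\ell)$. The probability of having left $[\ell/2,2\ell]$ at time $\sigma$ is thus at most $C$ times the probability that a $\nu$-walk moves by $\ell/2$ within $t$ steps. By truncation of the jumps at $\ell$ and Kolmogorov's inequality, this is at most $Ct\ell^{-\theta}\le C_K\eps$.

By \eqref{eq:tail}, each step before $\sigma$ creates on average at most $1+C\sum_{1\le m\le\ell}m^{\omega-a}\le C\ell^{1/2}$ inner edges. The expected number of inner edges of $\ex_\sigma$ is therefore at most $Ct\ell^{1/2}\le C_K\eps N$.

Let $E\in\Fcal_\sigma$ be the event that $P_\sigma\notin[\ell/2,2\ell]$ or that $\ex_\sigma$ has more than $\eps^{1/2}N$ inner edges. We have shown that $\Pb^{(\ell)}(E)\le C_K\eps^{1/2}$; here we may assume $\eps\le1$. Given $\Fcal_\sigma$, the content of the hole has law $\Pb^{(P_\sigma)}$. Proposition \ref{prop:count}(ii) then gives $\Pb^{(\ell)}(E,\,|\m|=N)\le C\ell^{-\omega}\Pb^{(\ell)}(E)$. Divide by $\Pb^{(\ell)}(|\m|=N)\ge c_K\ell^{-\omega}$.
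\end{proof}

\subsection{Uniform bounds on the volume of balls}

Let $\Acal_J$ be the set of maps such that
\[
|B(e,r_j)|\ge j^{-3D}r_j^D\qquad\text{for every edge $e$ and every }j\ge J .
\]
Let $\Bcal_J$ be the set of maps such that, for every $j\ge J$ with $r_j\ge1$, at most $2j^{-2}N$ edges $e$ satisfy $|B(e,r_j)|>j^{16}r_j^D$.

\begin{Prop}\label{prop:balls}
$\Pbar_K(\Acal_J^c)$ and $\Pbar_K(\Bcal_J^c)$ tend to $0$ as $J\to\infty$.
\end{Prop}

\begin{proof}
Put $v_j=j^{-2D}r_j^D$. Call an edge $e$ \emph{$j$-thin} if $d(e,f_*)\ge r_j+1$ and $|B(e,r_j)|<v_j$. There is no such edge if $v_j\le1$. By \eqref{eq:many2} and Proposition \ref{prop:vol}, the expected number of $j$-thin edges is at most $C_KNe^{-cj^2}$. Hence, outside an event of probability at most
\[
C_K\sum_{j\ge J}(j+1)^{2D}2^{jD}e^{-cj^2},
\]
there are fewer than $v_{j+1}$ $j$-thin edges for every $j\ge J$. This sum tends to $0$ as $J\to\infty$. Outside the exceptional event we claim that, for $j\ge J$,
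\begin{equation}\label{eq:boot}
|B(e,2r_j)|\ge v_j\qquad\text{whenever }d(e,f_*)\ge2r_j+1 .
\end{equation}
This is trivial when $v_j\le1$, and we argue by downward induction on $j$. Let $d(e,f_*)\ge2r_j+1$. By \eqref{eq:boot} for $j+1$, the ball $B(e,r_j)$ has at least $v_{j+1}$ edges. One of them, say $e'$, is not $j$-thin. Since $d(e',f_*)\ge r_j+1$, we get $|B(e',r_j)|\ge v_j$. The inclusion $B(e',r_j)\subset B(e,2r_j)$ proves \eqref{eq:boot}.

Now let $d(e,f_*)<2r_j+1$, and suppose that $v_j>1$, so that $r_j\ge1$. If no edge is at distance at least $2r_j+1$ from $f_*$, then $B(e,6r_j)$ contains all $N\ge v_j$ edges. Otherwise some edge $e'$ satisfies $2r_j+1\le d(e',f_*)<2r_j+2$, and $B(e',2r_j)\subset B(e,9r_j)$. In all cases $|B(e,16r_j)|\ge v_j$. Since $v_{j+4}\ge j^{-3D}r_j^D$ for large $j$, the map belongs to $\Acal_J$ when $J$ is large.

We turn to $\Bcal_J$. By \eqref{eq:many2} and Proposition \ref{prop:vol}, the expected number of edges with $d(e,f_*)\ge r_j+1$ and $|B(e,r_j)|>j^{16}r_j^D$ is at most $C_KNj^{-4}$. This number exceeds $j^{-2}N$ with probability at most $C_Kj^{-2}$. The edges with $d(e,f_*)<r_j+1$ are inner edges of the map $\ex_{\tau_\rho}$ of Lemma \ref{lem:root}, for $\rho=\lceil r_j\rceil+1\le3r_j$. For large $j$, there are more than $j^{-2}N$ of them with probability at most $C_K2^{-j/2}$. Sum over $j\ge J$.
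\end{proof}

\subsection{Absence of bottlenecks}

An \emph{$(r,R)$-bottleneck} is a triple of edges $(e,e_1,e_2)$ such that $d(e,e_1)\ge R$, $d(e,e_2)\ge R$, and every path in $\m^\dagger$ from $e_1$ to $e_2$ comes within distance $r$ of $e$. Let $\Ccal_{I,J}$ be the set of maps with no $(r_J,r_I)$-bottleneck. This set increases with $J$ and decreases with $I$.

\begin{Prop}\label{prop:neck}
For every $I$, $\Pbar_K(\Ccal_{I,J}^c)\to0$ as $J\to\infty$.
\end{Prop}

We first relate bottlenecks to filled holes.

\begin{Lem}\label{lem:separate}
Explore a map by layers up to time $\tau_\rho$, starting from a point $o$ which is either an opened edge or the root face. Let $e_1,e_2$ be edges at distance at least $\rho+R+2$ from $o$. Suppose that every path from $e_1$ to $e_2$ contains a point at distance less than $\rho-\Delta$ from $o$. Then $B(e_1,R)$ or $B(e_2,R)$ is contained in a single filled hole.
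\end{Lem}

\begin{proof}
Let $U$ be the content of the hole of $\ex_{\tau_\rho}$. Every edge of $U$ is at distance at least $\rho$ from $o$. Two edges with a common endpoint are joined by a dual path of length at most $\Delta$, which turns around this endpoint. As $U$ is connected, any two of its edges are joined by a dual path staying at distance at least $\rho-\Delta$ from $o$. Hence one of the two edges, say $e_1$, is not in $U$.

The faces within distance $R+\frac12$ of $e_1$ form a connected set in $\m^\dagger$. They have height larger than $\rho$, so none of them was revealed behind a selected edge. Each is therefore an internal face of $U$ or of the content of a filled hole, and two adjacent ones belong to the same content. This content is not $U$, and it contains $B(e_1,R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:neck}]
By monotonicity in $I$, Proposition \ref{prop:balls} and Lemma \ref{lem:degree}, it suffices to prove the following for each fixed $I\ge1$. The $\Pbar_K$-probability that the map lies in $\Acal_I$, has $\Delta\le\log^2N$, and has an $(r_{4J},r_I)$-bottleneck tends to $0$ as $J\to\infty$.

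Let $(e,e_1,e_2)$ be such a bottleneck, with $J\ge I+5$. Define $L$ by $L^\omega=(I+1)^{-3D}r_{I+1}^D$, so that $L^\omega=c_IN$. Since the map is in $\Acal_I$, both balls $B(e_i,r_{I+1})$ have at least $L^\omega$ edges. We distinguish two cases. In both, $N$ is large compared with $J$.

\medskip
\noindent$\rhd$ \textsc{The bottleneck is close to the root face.} Suppose that $d(e,f_*)<6r_J$. Take $\rho=\lceil8r_J\rceil$ in Lemma \ref{lem:root}. If the exploration from $f_*$ reaches time $\tau_\rho$, then Lemma \ref{lem:separate} applies with $R=r_{I+1}$, and $\ex_{\tau_\rho}$ has at least $c_IN$ inner edges. For large $J$, Lemma \ref{lem:root} shows that this case has probability at most $C_K2^{-J/2}$.

\medskip
\noindent$\rhd$ \textsc{The bottleneck is far from the root face.} Suppose that $d(e,f_*)\ge6r_J$. For large $J$,
\[
\prod_{i=1}^{J}\frac{|B(e,r_{J+3i})|}{|B(e,8r_{J+3i})|}\ge\frac{|B(e,r_{4J})|}{N}\ge(4J)^{-3D}2^{-4JD}\ge2^{-5JD}.
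\]
There is therefore a scale $j\in(J,4J]$ at which the volume is doubling, in the sense that
\begin{equation}\label{eq:doubling}
|B(e,r_j)|\ge2^{-5D}|B(e,8r_j)| .
\end{equation}
Set $\rho=\lceil3r_j\rceil$ and $p=\lfloor(r_j/A)^{1/\beta}\rfloor$, so that $p^\omega\asymp r_j^D=2^{-jD}N$. For an edge $e'$ with $d(e',f_*)\ge\rho$, let $G(e')$ be the number of $p$-good holes filled in $\mathfrak h_\rho(e')$. Let $E(e')$ be the event that one of its filled holes has at least $L^\omega$ edges. By \eqref{eq:goodvol}, we always have $G(e')\le\Gamma:=C2^{jD}$. Put
\[
X_j=\sum_{e':\,d(e',f_*)\ge\rho}\frac{\one_{E(e')}\one_{\{G(e')\le\Gamma\}}}{1+G(e')} .
\]
This variable is defined for every $j\in(J,4J]$, without reference to the bottleneck. By \eqref{eq:many2} and Proposition \ref{prop:large},
\begin{equation}\label{eq:Xupper}
\Eb_{\ell,N}[X_j]\le C_KN\,j\,(p/L)^{\theta+s}\le C_{K,I}\,N\,j\,2^{-j(\theta+s)/\beta}.
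\end{equation}

We now bound $X_j$ from below at a scale where \eqref{eq:doubling} holds. Let $e'\in B(e,r_j)$. Then $d(e',f_*)\ge\rho$, and every path from $e_1$ to $e_2$ comes within distance $2r_j<\rho-\Delta$ of $e'$. By Lemma \ref{lem:separate}, the event $E(e')$ occurs. Moreover $|B(e',5r_j)|\ge G(e')p^\omega/4$ by \eqref{eq:goodvol}, while $|B(e',5r_j)|\ge j^{-3D}r_j^D$ because the map is in $\Acal_I$. Hence
\[
1+G(e')\le Cj^{3D}\,\frac{|B(e',5r_j)|}{r_j^D}\le Cj^{3D}\,\frac{|B(e,8r_j)|}{r_j^D}.
\]
Summing over $e'\in B(e,r_j)$ and using \eqref{eq:doubling}, we get $X_j\ge cj^{-3D}2^{-jD}N$.

Recall that $D=\omega/\beta$ and $\theta+s-\omega=s-\frac12$. By \eqref{eq:Xupper} and Markov's inequality, the present case has probability at most
\[
C_{K,I}\sum_{j>J}j^{3D+1}\,2^{-j(s-1/2)/\beta}.
\]
This tends to $0$ as $J\to\infty$, since $s>\frac12$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

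By Lemma \ref{lem:transfer}, the conclusions of Lemma \ref{lem:degree} and of Propositions \ref{prop:balls} and \ref{prop:neck} hold for $M_n$ and for $M^{(\ell)}$. The rest of the proof is the same for both models.

\medskip
\noindent\textbf{Tightness.} Let $\m\in\Acal_J$ and $j\ge J$. A family of edges at mutual distances larger than $2r_j$ has at most $j^{3D}2^{jD}$ elements, because the corresponding balls of radius $r_j$ are disjoint. Hence $\Scal(\m)$ is covered by $j^{3D}2^{jD}$ balls of radius $2^{1-j}+N^{-1/D}$. Since $\Scal(\m)$ is connected, this also bounds its diameter. By Gromov's criterion, $\{\Scal(\m):\m\in\Acal_J\}$ is relatively compact, and tightness follows.

\medskip
\noindent\textbf{Reduction to a deterministic sequence.} Let $(\m_k)$ be a subsequence of the random maps such that $\Scal(\m_k)$ converges in law to $(S,d,\mu)$. By Skorokhod's theorem, we may assume that the convergence is almost sure. Fix $\eta>0$. We can choose $J$, integers $J_I\ge I+2$ for $I\ge1$, and a sequence $I_k\to\infty$, such that for large $k$ the event
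\[
\m_k\in\Acal_J\cap\Bcal_J\cap\bigcap_{I\le I_k}\Ccal_{I,J_I},\qquad\Delta(\m_k)\le\log^2|\m_k|
\]
has probability at least $1-\eta$. With probability at least $1-\eta$, it occurs for infinitely many $k$. As $\eta$ is arbitrary, it suffices to prove (i)--(iii) for the limit of a deterministic sequence of maps with these properties and with $|\m_k|\to\infty$.

\medskip
\noindent\textbf{Volume and dimension.} Embed all the spaces isometrically in one compact metric space, so that they converge for the Hausdorff distance and their measures converge weakly. The property $\Acal_J$ passes to the limit: every closed ball of radius $2^{-j}$ in $S$ has mass at least $j^{-3D}2^{-jD}$, for $j\ge J$. This proves the first half of (iii). It also shows that $\mu$ has full support and that the upper Minkowski dimension of $S$ is at most $D$.

Let $O_j$ be the open set of points $x\in S$ such that the open ball of radius $2^{-j-1}$ around $x$ has mass larger than $j^{16}2^{-jD}$. Let $Q$ be a compact subset of $O_j$. For large $k$, every edge $e$ of $\m_k$ within rescaled distance $2^{-j-2}$ of $Q$ satisfies $|B(e,r_j)|>j^{16}r_j^D$. This follows from the portmanteau theorem, applied to a finite cover of $Q$. The property $\Bcal_J$ then gives $\mu(Q)\le2j^{-2}$, and so $\mu(O_j)\le2j^{-2}$ for $j\ge J$.

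The Borel--Cantelli lemma yields the second half of (iii). By the mass distribution principle, every Borel set of positive mass has Hausdorff dimension at least $D$. This proves (ii). In particular $S$ is not a single point.

\medskip
\noindent\textbf{Topology.} We use the following theorem of Begle \cite{Beg}, in the form given in \cite{Mie08}.

\begin{quote}
\emph{Let $\Sigma_k$ be geodesic spaces homeomorphic to the two-sphere, which converge for the Gromov--Hausdorff topology to a space $S$ that is not a point. Suppose that for every $\eps>0$ there is $\delta>0$ such that, for large $k$, every loop in $\Sigma_k$ of diameter at most $\delta$ is contractible in its $\eps$-neighbourhood. Then $S$ is homeomorphic to the two-sphere.}
\end{quote}

Fill each face of $\m_k^\dagger$ with a round hemisphere whose equator has length equal to the degree of the face, and multiply distances by $|\m_k|^{-1/D}$. The resulting geodesic space $\Sigma_k$ is homeomorphic to the sphere. A hemisphere offers no shortcut between points of its equator, so the rescaled graph is isometrically embedded in $\Sigma_k$. Every point of $\Sigma_k$ is within distance $\delta_k=\Delta(\m_k)|\m_k|^{-1/D}$ of the midpoint of an edge. Since $\delta_k\to0$, the spaces $\Sigma_k$ converge to $S$.

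Fix $I$, and put $r=2^{-J_I-1}$ and $R=2^{1-I}$. Write $\overline B(x,r)$ for closed balls in $\Sigma_k$. We claim that, for large $k$ and every $x\in\Sigma_k$, at most one component of $\Sigma_k\setminus\overline B(x,r)$ is not contained in $\overline B(x,R)$. Otherwise, take points $y_1,y_2\notin\overline B(x,R)$ in different components, and edges $e,e_1,e_2$ within distance $\delta_k$ of $x,y_1,y_2$. Each $e_i$ is in the same component as $y_i$. In rescaled units, $(e,e_1,e_2)$ is then an $(r+\delta_k,R-2\delta_k)$-bottleneck. This contradicts $\m_k\in\Ccal_{I,J_I}$.

Consider a loop of diameter at most $r$ through a point $x$. If $\Sigma_k=\overline B(x,R)$, the loop is contractible in this ball. Otherwise, let $U$ be the unique component of $\Sigma_k\setminus\overline B(x,r)$ which is not contained in $\overline B(x,R)$. The set $\Sigma_k\setminus U$ is connected, contains the loop, and lies in $\overline B(x,R)$. Hence $U$ is a simply connected domain, and some closed topological disc in $U$ contains all the points at distance at least $2R$ from $x$. The complement of this disc is an open disc which contains the loop and lies in $\overline B(x,2R)$. In both cases the loop is contractible in its $2R$-neighbourhood.

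Since $I$ is arbitrary, Begle's theorem applies. This proves (i) and completes the proof of Theorem \ref{thm:main}. \qed

\section{Appendix: counting maps with a boundary}

We prove Proposition \ref{prop:count}. Define $\chi(0)=1/Z$ and $\chi(k)=\binom{2k-1}{k}q_kZ^{k-1}$ for $k\ge1$. By assumption $\chi$ is a probability measure with mean one, and $k^{\omega+1}\chi(k)$ has a positive limit. Let $T_j$ be the total progeny of $j$ independent Galton--Watson trees with offspring law $\chi$.

With an extra weight $t\le1$ per edge, the generating functions of vertex-pointed maps and of maps with two boundaries are
\[
\binom{2m}{m}R_t^m\qquad\text{and}\qquad\frac{pm}{p+m}\binom{2p}{p}\binom{2m}{m}R_t^{p+m},
\]
where $R_t$ is the least positive solution of $R_t=t\,g(R_t)$; see \cite{BDG,CF} and \cite[Chapter 3]{Cur}. This equation says that $R_t=Z\,\Eb[t^{T_1}]$. Write $v(\m)$ for the number of vertices, and $W^{(p,m)}_N$ for the part of $W^{(p,m)}$ coming from maps with $N$ edges. Extracting coefficients, we obtain
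\begin{align}
\Eb^{(m)}\big[v(\m)\one_{\{|\m|=N\}}\big]&=\frac{\binom{2m}{m}Z^m}{W^{(m)}}\,\Pb(T_m=N)\asymp m^\omega\,\Pb(T_m=N),\label{eq:pointed}\\
W^{(p,m)}_N&=W^{(p,m)}\,\Pb(T_{p+m}=N).\label{eq:cyl}
\end{align}

\medskip
\noindent\textbf{The total progeny.} By Kemperman's formula, $\Pb(T_j=N)$ is $j/N$ times the probability that $N$ independent variables of law $\chi$ add up to $N-j$. Gnedenko's local limit theorem \cite[Chapter 4]{IL} gives
\begin{equation}\label{eq:T1}
\Pb(T_j=N)\le CjN^{-1-1/\omega},
\end{equation}
and shows that $N^{1+1/\omega}\Pb(T_1=N)$ has a positive limit. The same theorem therefore applies to $T_j$, as a sum of $j$ copies of $T_1$. Uniformly in $N$, the quantity $j^\omega\Pb(T_j=N)$ is approximated by the density at $N/j^\omega$ of a positive stable law. In particular it is bounded. It is also bounded away from zero when $(j,N)$ is $K$-balanced and $N$ is large.

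If $T_j=N$, then each of the first $\lfloor j/2\rfloor$ trees has at most $N$ vertices. Conditioning on these trees, we get
\begin{equation}\label{eq:T2}
\Pb(T_j=N)\le Cj^{-\omega}\exp(-cjN^{-1/\omega})\le CNj^{-2\omega}.
\end{equation}

\medskip
\noindent\textbf{Proof of (i), (ii) and (iii).} Part (i) follows from \eqref{eq:cyl} and \eqref{eq:T2}. Part (iii) follows from \eqref{eq:pointed} and the inequality $v(\m)\le|\m|+1$.

For (ii), note that the degrees of the faces other than the root face add up to $2|\m|-2m$. Hence
\[
(2N-2m)\,\Pb^{(m)}(|\m|=N)=\sum_{k\ge1}\frac{q_kW_N^{(m,k)}}{W^{(m)}}\le Cm^\omega\sum_{k\ge1}k\chi(k)\frac{m}{m+k}\,\Pb(T_{m+k}=N).
\]
Since $\sum_kk\chi(k)=1$, the bounds \eqref{eq:T1} and \eqref{eq:T2} show that the right-hand side is at most $Cm^\omega\min(mN^{-1-1/\omega},Nm^{-2\omega})$. This proves (ii) when $N\ge2m$. When $N<2m$, the minimum in (ii) is of order $m^{-\omega}$, and \eqref{eq:pointed} and \eqref{eq:T2} bound the probability by $C\exp(-cm^{1-1/\omega})$.

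\medskip
\noindent\textbf{Proof of (iv).} Let $v$ be the origin of the root edge. As long as $v$ lies on the boundary of the hole, select the boundary edge which leaves $v$ in a fixed direction. When the hole splits, keep the part on whose boundary $v$ lies. At each step, the selected edge is glued to the other boundary edge at $v$ with probability $W^{(p-1)}/W^{(p)}\ge c$, where $p$ is the current half-perimeter. When this happens, all edges at $v$ are known and we stop. The number of steps thus has an exponential tail.

Consider the number of ends of inner edges attached to vertices on the boundary of the hole. It is initially zero, and it increases by at most two at each step. The final degree of $v$ is therefore at most twice the number of steps, and (iv) follows. \qed

\end{document}
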